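\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{piece}[theorem]{Step}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}[1]{\mathbb{S}^{#1}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\del}{\partial}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Span}{span}

\begin{document}

\title{Deformations of foliations in codimension at least two}
\author{Claude}
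\date{Autonomous unpublished manuscript}
\subjclass[2020]{57R30, 57R32}
\keywords{Foliation, plane field, parametric $h$--principle, four-manifold}

\begin{abstract}
We prove the parametric $h$--principle for foliations of codimension at least two on closed manifolds. In particular, two such foliations can be deformed into each other if and only if their Haefliger structures and differentials can.

When the leaves are surfaces, Haefliger structures drop out of the answer. On a closed manifold of dimension at least four, the space of $2$--dimensional foliations is weakly homotopy equivalent to the space of $2$--plane fields.
\end{abstract}

\maketitle

\section{Introduction}

In 1974 Thurston \cite{thurston} reduced the existence of foliations of codimension $q\geq2$ on closed manifolds to homotopy theory, and classified them up to concordance. His theorem does not say when one foliation can be \emph{deformed} into another through foliations, nor what the space of foliations looks like. This problem has been studied in depth on $3$--manifolds \cite{larcanche,eynard}, and on open manifolds it obeys an $h$--principle. For closed manifolds and $q\geq2$ there are known obstructions \cite{hurder}, but to our knowledge no general sufficient condition has been given, even for foliations by surfaces on $4$--manifolds.

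\subsection{Summary}

(Manifolds, maps and foliations are $C^\infty$, and $q\geq2$ always denotes the codimension. Two foliations are \emph{homotopic} if they are joined by a path of integrable plane fields.)

Topology of leaves can change abruptly along a path of foliations. The following is a version of an example recorded by Scorpan \cite[Example 3.1]{scorpan}.

\begin{example}[Y.\ Eliashberg]
\label{ex-torus}
Consider $\R^2\times\Sph1\times\R^{q-1}$, with $\rho$ the radius in the first factor and $\theta,z$ the coordinates in the other two. Let $\chi(\rho)$ be a bump function supported in an annulus, and let $\mu(z)\in[0,1]$ have compact support. In each slice $z=\text{const}$, the form
\[ (1-\mu\chi)\,d\theta+\mu\chi\,d\rho \]
is non-singular and integrable. For $\mu=0$ the leaves are parallel planes. Where $\mu\chi$ reaches $1$, they are tori. Since $\Sph1\times\R^{q-1}$ embeds in $\R^q$, this deformation fits inside any flow box.
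\end{example}

Our first result (Theorem~\ref{thm-surface}) is that foliations by surfaces are as flexible as they could be: in dimensions $\geq4$, their inclusion among all $2$--plane fields is a weak homotopy equivalence. Thus two of them are homotopic as soon as their plane fields are.

For leaves of arbitrary dimension that statement is false, and one has to remember the Haefliger structure. Our second result (Theorem~\ref{thm-deform}) is that nothing else has to be remembered, for any number of parameters.

Our proofs resemble the one that Scorpan \cite{scorpan} gives for existence on $4$--manifolds in that they confine the trouble to finitely many standard pieces and foliate each piece by a model. He can quote Thurston's theorem to integrate his plane fields; with parameters, that step has to be proved. Our pieces must also appear and disappear as the parameter moves, and Example~\ref{ex-torus} is what allows them to. The outside tools are Herman's theorem on circle diffeomorphisms and the Gromov--Phillips transversality theorem.

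The results are stated in Section~\ref{sec-statements} and compared with earlier work in Section~\ref{sec-context}. They are proved in Section~\ref{sec-proofs}, except for a general position lemma kept for Section~\ref{sec-appendix}.

\subsection{Why deform?}

If one hopes to learn about a manifold from its foliations, one should know which of their features survive deformation. For foliations by surfaces, the answer is that only the homotopy class of the plane field does. This applies to the singular foliations of \cite{scorpan} as well, Lefschetz pencils included (Corollary~\ref{cor-four}).

Another reason comes from Poisson geometry, where $h$--principles for regular structures are known under openness assumptions \cite{bertelson,ff}. In rank two we obtain one on closed manifolds (Corollary~\ref{cor-poisson}).

\section{Statements}
\label{sec-statements}

(We write $I=[0,1]$, and $S$ for a closed disk of any dimension $k\geq0$. A \emph{family} depends continuously on $s\in S$ in the $C^\infty$ topology. When the given data are smooth in $s$, our constructions can be made smooth in all parameters.)

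\subsection{Foliations by surfaces}

\begin{theorem}[Surface Theorem]
\label{thm-surface}
Let $M$ be a closed manifold of dimension at least $4$. The inclusion
\[ \{\text{$2$--dimensional foliations of $M$}\}\ \subset\ \{\text{$2$--plane fields on $M$}\} \]
is a weak homotopy equivalence for the $C^\infty$ topology.
\end{theorem}

We will prove it in the following relative form, in which $M$ need not be compact.

\begin{theorem}[Relative version]
\label{thm-relative}
Let $\tau_s$, $s\in S$, be a family of $2$--plane fields on a manifold $M$ of dimension at least $4$. Let $U\subset M\times\Int S$ be open, and assume that $\tau$ is integrable on $U$ outside a compact subset $C\subset U$. Then a homotopy with compact support in $U$ makes $\tau$ integrable on all of $U$.
\end{theorem}

To deduce Theorem~\ref{thm-surface}, start with a family that is integrable over $\del S$. Reparametrize $S$ radially so that it is integrable near $\del S$, and take $U=M\times\Int S$. This deforms the family, rel $\del S$, into the space of foliations.

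\subsection{Leaves of any dimension}

A \emph{formal foliation} of codimension $q$ on $M$ is a germ, along the diagonal of $M\times M$, of a codimension-$q$ foliation $\M$ transverse to the slices $\{x\}\times M$. The members of a family are required to be defined on a common neighborhood of the diagonal. A foliation $\F$ of $M$ is identified with the formal foliation $\mathrm{pr}_2^*\F$, and formal foliations of this kind are called \emph{genuine}.

\begin{theorem}[Deformation Theorem]
\label{thm-deform}
Let $M$ be a closed manifold and let $q\geq2$. Let $\M_s$, $s\in S$, be a family of formal foliations of codimension $q$, genuine over $\del S$. Then $\M$ is homotopic to a family of genuine foliations, through families that are genuine over $\del S$.

In other words, the inclusion of foliations among formal foliations is a weak homotopy equivalence.
\end{theorem}

\begin{remark}
\label{rk-haefliger}
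Formal foliations are a way of packaging the data in Thurston's theorem. Recall that a \emph{Haefliger structure} $\gamma$ with normal bundle $\nu$ is a germ, along the zero section of $\nu$, of a foliation complementary to the fibers \cite{haefliger,meigniez}. Thurston's data are pairs $(\gamma,\omega)$, with $\omega\colon T_M\to\nu$ an epimorphism.

Fix a metric on $M$. A pair gives a formal foliation, by pulling $\gamma$ back through $(x,x')\mapsto\omega(\exp_x^{-1}x')$. Conversely, a formal foliation $\M$ cuts out a codimension-$q$ plane in each $T_xM$; let $\nu$ be the orthogonal complement and $\omega$ the orthogonal projection onto it. Pulling $\M$ back through $\nu_x\ni v\mapsto(x,\exp_xv)$ gives a Haefliger structure. For a genuine $\F$ this is its usual Haefliger structure, and $\omega$ is its \emph{differential} $T_M\to N_\F$.

Going from $\M$ to the pair and back replaces $\M$ by its pull-back through $(x,\exp_xv)\mapsto(x,\exp_x\omega v)$. The linear homotopy from $\omega$ to the identity joins this pull-back to $\M$ through formal foliations.
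\end{remark}

\begin{corollary}[Criterion for homotopy]
\label{cor-criterion}
Two foliations of codimension $q\geq2$ on a closed manifold are homotopic if and only if their Haefliger structures and differentials are joined by a path of pairs $(\gamma_s,\omega_s)$.

In particular, assume that $\F_0$ and $\F_1$ are the ends of a Haefliger structure on $M\times I$ with normal bundle $\nu$, and that their differentials are joined by epimorphisms $T_M\to\nu|_{M\times s}$. Then $\F_0$ and $\F_1$ are homotopic.
\end{corollary}

\begin{proof}
A path of foliations gives a path of pairs. Conversely, by Remark~\ref{rk-haefliger} a path of pairs gives a path of formal foliations from $\F_0$ to $\F_1$, and Theorem~\ref{thm-deform} applies with $k=1$. For the last statement, restrict the Haefliger structure to the slices $M\times s$.
\end{proof}

\subsection{Two applications}

Scorpan \cite[Theorem 2.1]{scorpan} builds foliations on $4$--manifolds with prescribed singularities and Euler classes. Here is the matching uniqueness statement.

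\begin{corollary}[Four-manifolds]
\label{cor-four}
Let $M$ be a closed oriented simply-connected $4$--manifold. Fix finitely many disjoint closed balls (possibly none), and a singular foliation near them. Consider the oriented $2$--dimensional foliations $\F$ that agree with it near the balls, are non-singular elsewhere, and have given Euler classes $e(T_\F)$ and $e(N_\F)$. Up to homotopy fixed on the balls, there are at most four of them.
\end{corollary}

\begin{proof}
Let $X$ be $M$ with the open balls removed. By Theorem~\ref{thm-relative} it suffices to count oriented plane fields on $X$ up to homotopy rel $\del X$. These are pairs of unit sections of $\Lambda^+$ and $\Lambda^-$, that is, sections of a bundle with fiber $\Sph2\times\Sph2$. The complements of the two sections have Euler classes $e(T_\F)\pm e(N_\F)$, up to sign. Hence twice the primary difference class of two of our plane fields is zero. This class lies in two copies of the torsion-free group $H^2(X,\del X;\Z)=H^2(M;\Z)$, so it vanishes. Next, $H^3(X,\del X;\Z)=H_1(X;\Z)=0$. What remains is $H^4\bigl(X,\del X;\pi_4(\Sph2\times\Sph2)\bigr)=\Z_2\oplus\Z_2$.
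\end{proof}

\begin{corollary}[Poisson structures]
\label{cor-poisson}
On a closed manifold of dimension at least $4$, the inclusion of Poisson structures of constant rank $2$ among bivector fields of constant rank $2$ is a weak homotopy equivalence.
\end{corollary}

\begin{proof}
Given a metric, such a bivector field amounts to an oriented plane field and a positive function. It is Poisson exactly when the plane field is integrable. Orientations are carried along by the homotopies of Theorem~\ref{thm-relative}.
\end{proof}

\section{Context}
\label{sec-context}

\subsection{Existence and concordance}

Without parameters, the basic result is:

\begin{theorem}[W.\ Thurston 1974]
Let $(\gamma,\omega)$ be a pair of codimension $q\geq2$ on a closed manifold. Then there is a foliation whose Haefliger structure is concordant to $\gamma$ and whose differential is homotopic to $\omega$. Moreover, in dimensions at least $4$ every $2$--plane field is homotopic to a foliation.
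\end{theorem}

The first part was proved again by Eliashberg and Mishachev \cite{wrinkling}, and was refined by Meigniez \cite{meigniez}. Thurston's direct proof of the second part was written up by Mitsumatsu and Vogt \cite{mv}. So the case $k=0$ of our theorems is due to Thurston. The parametric theorem for \emph{open} manifolds comes from the work of Gromov, Phillips and Haefliger; see \cite[\S2]{meigniez} for a statement.

The relative form of Thurston's theorem produces foliations on $M\times I$, but these are in general tangent to the slices $M\times s$ at some points, and so do not give paths of foliations. Corollary~\ref{cor-criterion} closes this gap. In the other direction, a path of foliations need not give a concordance, because secondary classes can vary along it. This is why Theorem~\ref{thm-deform} is phrased with families of Haefliger structures and not with maps to $B\Gamma_q$.

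\subsection{Three-manifolds}

Larcanch\'e \cite{larcanche} used Herman's theorem to foliate solid tori in a way that depends continuously on the boundary holonomy, and so connected large classes of foliations on $3$--manifolds. Eynard-Bontemps \cite{eynard} then proved that, on every closed $3$--manifold, the inclusion of foliations among plane fields is a bijection on connected components. The paths that her theorem provides between arbitrary smooth foliations consist of $C^1$ foliations.

Our argument says nothing in codimension one, since it needs closed transversals inside a flow box.

\subsection{What cannot be expected}

Theorem~\ref{thm-surface} does not extend to leaves of all dimensions. Bott \cite{bott} found plane fields that are not homotopic to foliations. Hurder \cite{hurder} used rigid secondary classes to distinguish foliations whose plane fields are homotopic. Both obstructions depend only on the underlying Haefliger structures. Theorem~\ref{thm-deform} shows that every obstruction, in every number of parameters, is already present at the formal level. It does not compute the homotopy type of the space of formal foliations.

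\subsection{Borrowed ideas}

Leaving holes and filling them by Reeb-type components, after writing their holonomy as a product of conjugates of twists, is Thurston's method \cite{thurston,mv}. The use of Herman's theorem for continuous dependence is Larcanch\'e's. Splitting a diffeomorphism one coordinate at a time and applying Herman's theorem along circles is taken from Haller, Rybicki and Teichmann \cite{hrt}. Reducing to an extension problem through the theorem for open manifolds, and solving it at the price of holes multiplied by a closed manifold, follows Meigniez's version \cite{meigniez} of Thurston's inflation.

What we add are two ways of producing holes (Lemmas~\ref{lemma-sweep} and \ref{lemma-step}) that use no triangulations and can be localized in the parameter, and a filling that can be switched off (Proposition~\ref{prop-fill}).

\section{Proofs}
\label{sec-proofs}

Fix once and for all a smooth non-decreasing function $\beta\colon\R\to[0,1]$ that is $0$ on $(-\infty,0.4]$ and $1$ on $[0.6,\infty)$.

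\subsection{Herman's theorem}

Write $R_a$ for the rotation of $\Sph1=\R/\Z$ by $a$, and let $\alpha=(\sqrt5-1)/2$.

\begin{theorem}[M.\ Herman]
\label{thm-herman}
There is a smooth map $p\mapsto(\lambda,g)\in\R\times\Diff_+(\Sph1)$, defined on a $C^\infty$ neighborhood of the identity in $\Diff_+(\Sph1)$, that sends $\id$ to $(0,\id)$ and satisfies
\[ p=R_\lambda\circ g\circ R_\alpha\circ g^{-1}\circ R_{-\alpha}. \]
\end{theorem}

See \cite[Annexe]{herman}. Smoothness, as a map of Fr\'echet manifolds, comes from the Nash--Moser theorem \cite{hamilton}; see \cite{hrt}. Thus, if $p$ depends smoothly on some variables and continuously on a parameter, then so do $\lambda$ and $g$.

\subsection{Filling holes}

Let $Y$ be $\R^q$ or an open ball in it, and let $(x,t,y)$ be coordinates on $I\times I\times Y$. Let $O$ be a manifold of parameters, possibly non-compact or with corners. A \emph{shear} is a family $c_s(t,y)$ of time-dependent vector fields on $Y$, with compact support in $(0,1)\times Y\times O$. It defines the plane fields
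\[ \xi_c=\Span\bigl(\del_x,\ \del_t+\beta(x)\,c\bigr). \]
These are integrable outside a compact subset of $(0,1)^2\times Y\times O$. A \emph{filling} of $c$ is a family of $2$--dimensional foliations that agrees with $\xi_c$ outside some compact subset of $(0,1)^2\times Y\times O$. Note that the compactness includes the parameter: for $s$ outside a compact set, a filling is the product foliation $\xi_0$.

\begin{proposition}[Filling]
\label{prop-fill}
Every shear $c$ has a filling. The filling can be chosen homotopic to $\xi_c$ through plane fields, by a homotopy with compact support in $(0,1)^2\times Y\times O$.
\end{proposition}

We may take $Y=\R^q$. We describe a shear by its flow $P_s(t)$, which is the identity for $t$ near $0$ and is independent of $t$ near $1$. These flows form a group under pointwise composition. Call two flows \emph{homotopic} if they are joined by a smooth path $P^a$, $a\in I$, of flows of shears, with supports in a common compact set and with $P^a(1)$ independent of $a$. The proof takes three steps.

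\begin{piece}
\label{pc-operations}
\emph{Fillable flows are closed under homotopy, under products, and under conjugation by families of diffeomorphisms of $Y$.}

Given a homotopy $P^a$, the surfaces $(x,t)\mapsto\bigl(x,t,P^{\beta(x)}(t)y\bigr)$ foliate $I\times I\times Y$. This foliation is $\Span(\del_x,\del_t+c^0)$ near $x=0$ and $\Span(\del_x,\del_t+c^1)$ near $x=1$, where $c^a$ generates $P^a$. It is $\xi_0$ near $t=0$ and $t=1$, and for $(y,s)$ outside a compact set. Place it after a filling of $c^0$ in the $x$--direction, and rescale $x$. The result fills $c^1$.

Placing fillings of $P$ and $Q$ one after the other in the $t$--direction fills the flow $Q(2t-1)P(2t)$, where flows are extended as constants outside $I$. This flow is homotopic to $Q(t)P(t)$, by linear interpolation of the times. Finally, a diffeomorphism of $Y$ carries a filling of a flow to a filling of its conjugate.
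\end{piece}

\begin{piece}
\label{pc-twist}
Fix an embedding $\Sph1\times\R^{q-1}\subset Y$, with coordinates $(\theta,z)$. For a function $a_s(z)$ with compact support in $\R^{q-1}\times O$, let $R_a$ be the diffeomorphism $(\theta,z)\mapsto(\theta+a_s(z),z)$, extended by the identity. Call the flow $R_{\beta(t)a}$ a \emph{twist}. \emph{Twists are fillable.}

Here $\xi_c$ is tangent to the slices $z=\text{const}$, in which it is the kernel of $d\theta-a\eta$, with $\eta=\beta(x)\beta'(t)\,dt$. Let $\rho$ be the distance to the center of $I\times I$. Then $\eta$ is closed on $\{\rho\geq0.2\}$. Choose $\chi(\rho)\in[0,1]$ supported in $(0.2,0.4)$ and equal to $1$ near $0.3$. Choose $\mu_s(z)\in[0,1]$ with compact support in $\R^{q-1}\times O$ and equal to $1$ on $\supp a$. In each slice, set
\[
\Omega=\begin{cases}
(1-\mu\chi)(d\theta-a\eta)+\mu\chi\,d\rho &\text{if }\rho\geq0.3,\\
(1-\mu\chi)\,d\theta+\mu\chi\,d\rho &\text{if }\rho\leq0.3.
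\end{cases}
\]
Near $\rho=0.3$ the two formulas differ by $(1-\mu)a\eta=0$. The form $\Omega$ vanishes nowhere. Each formula has the shape $f_1(\rho)\zeta+f_2(\rho)\,d\rho$ with $\zeta$ closed, so $\Omega\wedge d\Omega=0$. Finally, $\Omega=d\theta-a\eta$ where $\rho\geq0.4$ or $\mu=0$. So the kernels of $\Omega$ form a filling. Between $\supp a$ and the complement of $\supp\mu$, the tori are removed exactly as in Example~\ref{ex-torus}.
\end{piece}

\begin{piece}
\label{pc-all}
\emph{Every flow $P$ is fillable.}

The flow $P$ is homotopic to $P(\beta(t))$, which is the product of the flows
\[ P\bigl(\tfrac jN\beta(t)\bigr)\circ P\bigl(\tfrac{j-1}N\beta(t)\bigr)^{-1},\qquad j=1,\dots,N. \]
Taking $N$ large, we may assume that all the $P_s(t)$ are supported in a fixed cube and are as $C^\infty$--close to the identity as we wish.

For a diffeomorphism $f=(f_1,\dots,f_q)$ of this kind, the maps
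\[ f^{(i)}(y)=\bigl(f_1(y),\dots,f_i(y),y_{i+1},\dots,y_q\bigr) \]
are diffeomorphisms of the same kind. Moreover $f$ is the product of the maps $f^{(i)}\circ(f^{(i-1)})^{-1}$, and each of these changes only one coordinate. So we may assume that $P$ changes only one coordinate.

Because $q\geq2$, there is an embedding $\Sph1\times\R^{q-1}\subset\R^q$ whose image contains the cube, and whose circles contain the segments of the cube in that coordinate direction. Then $P_s(t)(\theta,z)=(p_{s,t,z}(\theta),z)$, and Theorem~\ref{thm-herman} applies to each $p_{s,t,z}$. It gives functions $\lambda_s(t)$ of $z$, and a flow $G_s(t)(\theta,z)=(g_{s,t,z}(\theta),z)$. Both are trivial wherever $p_{s,t,z}=\id$. Choose $\psi_s(z)$ with compact support, equal to $\alpha$ wherever some $p_{s,t,z}$ is not the identity. Then
\[ P(t)=R_{\lambda(t)}\circ H(t,1),\qquad\text{where}\quad
 H(t,t')=G(t)\,R_{\beta(t')\psi}\,G(t)^{-1}R_{-\beta(t')\psi}. \]
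The first factor is linearly homotopic to the twist $R_{\beta(t)\lambda(1)}$. Since $H$ is the identity whenever one of its arguments is near $0$, the flow $H(t,1)$ is homotopic to $H(t,t)$, and then to $H(1,t)$. The latter is a conjugate of a twist times a twist. Steps~\ref{pc-operations} and \ref{pc-twist} now show that $P$ is fillable.
\end{piece}

\begin{proof}[Proof of Proposition~\ref{prop-fill}]
Only the homotopy is missing. Apply Step~\ref{pc-all} to the shear $\beta(r)c_s$, with parameters $(s,r)\in O\times(0,1]$. The resulting filling $\F_{s,r}$ equals $\xi_0$ for $r$ near $0$. Let $A_{s,r}$ be the automorphism of the tangent bundle that fixes $\del_x$ and $T_Y$ and sends $\del_t$ to $\del_t+(1-\beta(r))\beta(x)c_s$. It takes $\xi_{\beta(r)c}$ to $\xi_c$. Hence the plane fields $A_{s,r}(T_{\F_{s,r}})$ form a compactly supported homotopy from $\xi_c$ to the filling $\F_{s,1}$.
\end{proof}

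\subsection{Sweeping a plane field into holes}

A \emph{hole} of a family $\tau$ of $2$--plane fields is a family of embeddings $I\times I\times\overline Y\to M$, $s\in\overline O$, that pull $\tau$ back to $\xi_c$ for some shear $c$. Here $Y$ is an open $q$--ball, $q=\dim M-2$, and $O$ is open in $S$. The \emph{body} of the hole is the compact subset of $M\times S$ covered by these embeddings.

\begin{lemma}
\label{lemma-sweep}
Let $\tau$, $U$, $C$ be as in Theorem~\ref{thm-relative}. After a homotopy with compact support in $U$, the family $\tau$ has finitely many holes with disjoint bodies in $U$, and is integrable on the rest of $U$.
\end{lemma}

\begin{proof}
A \emph{box} consists of a chart $\{|x|\leq1,\ |t|\leq1,\ |y|\leq4\}$ in $M$ and a closed ball $S'\subset\Int S$, on which $\tau$ is spanned by $\del_x+a$ and $\del_t+a'$, with $a,a'$ in the $y$--directions and $|a|<1$. Its \emph{core} is the open set $\{|x|,|t|,|y|<1\}\times\Int S'$. Each point of $C$ lies in a core, and a box remains a box after a $C^0$--small change of $\tau$. We argue by induction on the number of cores used to cover $C$. If it is zero, there is nothing to do.

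Let $U_1$ be the first core and $U_2$ the union of the others. Flowing along $\del_x+a$ from $\{x=0,\ |y|<3\}$ gives new coordinates, depending on $s$, on an open set that contains $U_1$. In these coordinates
\[ \tau=\Span\bigl(\del_x,\ \del_t+b(x,w)\bigr),\qquad w=(t,y,s), \]
with $b$ in the $y$--directions. Integrability means $\del_xb=0$. We will replace $b$ by a staircase in $x$.

Choose compact sets $C_1,C_2$ with
\[ C\setminus U_2\subset\Int C_1,\qquad C_1\subset\Int C_2,\qquad C_2\subset U\cap U_1, \]
and a function $\psi\in[0,1]$ with compact support in $U\cap U_1$, equal to $1$ on $C_2$. For a small $\delta>0$, write $J_j=[j\delta,(j+1)\delta]$ and $b_j(w)=b(j\delta,w)$. Let $\sigma\colon\R\to\R$ be a smooth map that preserves each $J_j$, equals $j\delta$ on its left half, and equals $(j+1)\delta$ near its right end. Put
\[ b^\sigma(x,w)=b\bigl(x+\psi(x,w)(\sigma(x)-x),\ w\bigr). \]

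Next choose functions $\varphi_1(w),\dots,\varphi_m(w)\geq0$, with supports of diameter less than $\delta$, whose sum is at most $1$ and equals $1$ on the projection of $C_1$. Call $(j,i)$ \emph{active} if $J_j\times\supp\varphi_i$ meets $C_1$; for small $\delta$ this set then lies in $\Int C_2$. In the interior of the left half of $J_j$ choose disjoint closed intervals $J_{j,1},\dots,J_{j,m}$, and let $\beta_{j,i}$ be $\beta$ rescaled from $I$ to $J_{j,i}$. For $x\in J_j$, define
\[ \tilde b=b^\sigma+\sum_{i\,:\,(j,i)\text{ active}}
 \varphi_i\cdot\bigl(b_j+\beta_{j,i}(x)(b_{j+1}-b_j)-b^\sigma\bigr). \]
The sum vanishes near the ends of $J_j$, so $\tilde b$ is smooth. Each value $\tilde b(x,w)$ is a convex combination of values of $b$ on $J_j\times\{w\}$. Therefore $\tilde b-b=O(\delta)$, and $\tilde b=b$ on every such segment on which $b$ is constant. The linear homotopy from $b$ to $\tilde b$ has compact support in $U$.

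Let $(j,i)$ be active. At the points of $C_2$ with $x$ near $J_{j,i}$ we have
\[ \tilde b=b'(w)+\beta_{j,i}(x)\,c(w),\qquad c=\varphi_i\cdot(b_{j+1}-b_j), \]
where $b'$ is a convex combination of $b_j$ and $b_{j+1}$, and so is bounded independently of $\delta$. Hence $\supp\varphi_i$ lies in the interior of a family of flow boxes for $\del_t+b'$, of total diameter $O(\delta)$. For small $\delta$, its product with $J_{j,i}$ lies in $\Int C_2$. In flow-box coordinates $\del_t+b'$ becomes $\del_t$, so this product is the body of a hole. These bodies are disjoint, because the intervals $J_{j,i}$ are. The last formula also shows that, in a neighborhood of each body, $\del_x\tilde b$ vanishes outside the body.

Let $C'$ be the closure of the set of points of $U$, outside the bodies, where the new family is not integrable. We have just seen that $C'$ misses the bodies. If $(x,w)\in C_1$ and $x\in J_j$, then the active $\varphi_i(w)$ add up to $1$, and $b^\sigma$ cancels from $\tilde b$ along $J_j\times\{w\}$. So $C'$ misses $\Int C_1$. It also lies within $O(\delta)$ of $C$. For small $\delta$ it is thus a compact subset of $U\cap U_2$, and the other boxes are still boxes. Now apply the induction hypothesis to $C'$, in the complement of the bodies in $U$.
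\end{proof}

\begin{proof}[Proof of Theorems \ref{thm-relative} and \ref{thm-surface}]
Create holes by Lemma~\ref{lemma-sweep}, and fill each of them by Proposition~\ref{prop-fill}.
\end{proof}

\subsection{Reduction to a collar}
\label{sec-collar}

We turn to Theorem~\ref{thm-deform}. We may assume that $M$ is connected and that $\M_s$ is genuine for $s$ near $\del S$. Let $N\subset M\times M$ be an open neighborhood of the diagonal on which all the $\M_s$ are defined.

A \emph{formal map} on a codimension-zero submanifold $W\subset M$ is a germ, along the diagonal, of a map $\Phi\colon W\times W\to N$ such that each $\Phi(x,\cdot)$ is transverse to $\M_s$. It defines the formal foliation $\Phi^*\M_s$. Call $\Phi$ \emph{holonomic} if $\Phi(x,x')=g(x')$ for some map $g$. In that case $\Phi^*\M_s$ is the genuine foliation $g^*\M_s$.

\begin{theorem}[M.\ Gromov, A.\ Phillips]
\label{thm-gp}
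Let $W$ be compact and connected, with non-empty boundary, and let $\Lambda$ be $S$ or $S\times I$. A smooth family of formal maps on $W$, parametrized by $\Lambda$ and holonomic near $\del\Lambda$, is homotopic to a smooth holonomic family, rel a neighborhood of $\del\Lambda$.
\end{theorem}

This is the transversality theorem of \cite{gromov,phillips}. It is usually stated for the $1$--jets of the maps $\Phi(x,\cdot)$ at $x$. That is equivalent, since the germs with a given $1$--jet form a convex set in exponential coordinates. It is also usually stated for a fixed foliation on $N$, but the proof in \cite[\S7.2]{em} applies unchanged. Indeed, parametric holonomic approximation \cite[Theorem 3.1.2]{em} does not involve the foliation. It provides holonomic jets close to the given ones near a perturbed spine of $W$. These are transverse because transversality is open in the pair (parameter, jet), and one then compresses $W$ into a neighborhood of that spine.

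Choose a smooth function $\epsilon(s)\in[0,1]$, equal to $1$ near $\del S$ and supported where $\M_s$ is genuine. The formal maps
\[ \Phi_s(x,x')=\bigl(\exp_x(\epsilon(s)\exp_x^{-1}x'),\ x'\bigr) \]
satisfy $\Phi_s^*\M_s=\M_s$, and they are holonomic near $\del S$.

Write $M=W_-\cup W_+$, where $W_+$ is a closed ball and $W_-$ is the complement of a smaller open ball. Their intersection is a collar $V\times[-1,1]$, with coordinates $(v,u)$ and with $\del W_\mp=V\times\{\pm1\}$. A \emph{splice} consists of formal maps $\Phi^\pm$ on $W_\pm$ and a smooth path $\Phi_t$, $t\in I$, of formal maps on the collar, from $\Phi^-$ to $\Phi^+$. It defines a formal map on $M$, given on the collar by
\[ (x,x')\longmapsto\Phi_{\beta(u(x))}(x,x'). \]
We only allow families of splices that are holonomic and independent of $t$ for $s$ near $\del S$. A homotopy of such families then gives a homotopy of formal foliations that is genuine near $\del S$.

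Start with the restrictions of $\Phi_s$ and the constant path. Apply Theorem~\ref{thm-gp} on $W_-$ and on $W_+$, and append the two homotopies to the ends of the path. Then apply it on the collar, with $\Lambda=S\times I$. We arrive at a \emph{holonomic} splice: transverse maps $g_s^\pm\colon W_\pm\to N$, joined on the collar by a path of transverse maps $g_{s,t}$. It remains to absorb this path into a foliation.

\subsection{Crossing the collar}

Call a family of paths $g_{s,t}$ of transverse maps on the collar \emph{absorbable} if the following holds. For every small $\varepsilon>0$ there are a number $\delta>0$, a continuous function $\kappa\colon I\to I$ from $0$ to $1$, and a family of foliations $\G_{s,r}$ of the collar, $r\in I$, such that
\begin{align*}
\G_{s,r}&=g_{s,0}^*\M_s &&\text{if $r=0$ or $u\leq-\varepsilon$},\\
\G_{s,r}&=g_{s,\kappa(r)}^*\M_s &&\text{if $u\geq-\delta$}.
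\end{align*}
A concatenation of absorbable paths is absorbable: absorb the first path, and then absorb the second with an $\varepsilon$ smaller than the first $\delta$.

One would like simply to let $t$ increase quickly with $u$. This fails only where the foliation is tangent to $V$. To handle such points we need a general position condition.

Let $g$ be a map of the collar transverse to $\M_s$, and let $v\in V$. Choose a family of foliation charts for $\M$ near $g(v,0)$, for parameters near $s$, with transverse coordinates $\pi_s$ in $\R^q$. Then $f=\pi_s\circ g$ is a submersion. Write $d_Vf$ for its differential along $V$. Call $v$ \emph{good} for $(g,s)$ if, for some such charts, there are a vector $e\in\R^q$ and a closed ball $B\subset V$, with $v\in\Int B$ and with $f$ defined near $B\times0$, such that:
\begin{itemize}
\item[(G1)] at each point of $B\times0$, every non-zero linear form $\ell$ on $\R^q$ with $\ell\circ d_Vf=0$ satisfies $\ell(e)\,\ell(\del_uf)>0$;
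\item[(G2)] $f(v,0)$ is a regular value of the restriction of $f$ to $\del B\times0$.
\end{itemize}
By compactness, both conditions persist, with the same $B$ and $e$, under small changes of $v$ and $s$ and $C^1$--small changes of $g$.

\begin{lemma}[General position]
\label{lemma-general}
A family $g_{s,t}$ of transverse maps on the collar has arbitrarily $C^1$--small perturbations, supported in the interior of the collar, for which every $v\in V$ is good for every $(g_{s,t},s)$.
\end{lemma}

The proof is in Section~\ref{sec-appendix}. Near a good point, paths can be absorbed:

\begin{lemma}[One step]
\label{lemma-step}
Let $v$ be good for $(g,s_0)$. For all small enough open neighborhoods $B'$ of $v$ and $O$ of $s_0$, and every small enough $C^1$ neighborhood $\U$ of $g$, the following holds. If a family of paths $g_{s,t}$ lies in $\U$ for $s\in O$, and is independent of $t$ over the complement of a compact subset of $B'\times O$ in $V\times S$, then it is absorbable.
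\end{lemma}

\begin{proof}
Let $y_0=f(v,0)$, and let $\Sigma$ be its preimage in $\del B=\del B\times0$. This is a closed manifold, possibly empty. By (G2), the preimage in $\del B$ of a small ball around $y_0$ is the product of $\Sigma$ with that ball. Let $\mathrm{pr}$ be its projection to $\Sigma$, and let $Y$ be the concentric ball of half the radius. Choose a thin collar $A=\del B\times I$ of $\del B$ in $B$, missing $v$, with coordinate $x\in I$ equal to $0$ on $\del B$. Choose a function $\eta\geq0$ with compact support in $Y$, equal to $1$ near $y_0$. Let $\phi_a$ be the flow of the vector field $Z=\eta e$ on $\R^q$.

Write $f_{s,t}=\pi_s\circ g_{s,t}$. If $A$ is thin and $B',O,\U,\varepsilon$ are small, then for $s\in O$, $t\in I$ and $u\in[-\varepsilon,0]$ we have:
\begin{itemize}
\item[(a)] the inequality of (G1) holds for $f_{s,t}$ on $B\times\{u\}$;
\item[(b)] $B'\subset B\setminus A$, and $\eta\circ f_{s,t}=1$ on $B'\times\{u\}$;
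\item[(c)] $(\mathrm{pr},x,u,f_{s,0})$ is a diffeomorphism from the part of $A\times[-\varepsilon,0]$ where $f_{s,0}\in Y$ onto $\Sigma\times I\times[-\varepsilon,0]\times Y$.
\end{itemize}

Put $T=T_r(u)=\beta(r)\,\beta(1+u/\varepsilon)$. It increases from $0$ to $\beta(r)$ across $[-\varepsilon,0]$. Let $K(s)\geq0$ be a function with compact support in $O$, to be chosen. On $B\times[-\varepsilon,0]$ define
\[ F_{s,r}(b,u)=\phi_{K(s)T}\bigl(f_{s,T}(b,u)\bigr). \]
Since the flow $\phi$ preserves $Z$, we get
\[ d_VF=D\phi\circ d_Vf,\qquad
 \del_uF=D\phi\bigl(\del_uf+T'(u)\,(K\eta(f)\,e+\del_tf)\bigr). \]
Consider the unit linear forms $\ell$ with $\ell\circ d_Vf=0$, signed so that $\ell(e)>0$. By (a) they satisfy $\ell(\del_uf)>0$. Over the compact support of $\del_tf$, the numbers $\ell(e)$ have a positive lower bound, and $\eta(f)=1$ by (b). So we can choose $K$ so large there that
\[ \ell\bigl(K\eta(f)\,e+\del_tf\bigr)\geq0 \]
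everywhere. As $T'\geq0$, no non-zero linear form kills both $d_VF$ and $\del_uF$. Thus $F_{s,r}$ is a submersion.

Its fibers foliate $B\times[-\varepsilon,0]$. Near $u=-\varepsilon$ they are the fibers of $f_{s,0}$. Near $u=0$ they are the fibers of $f_{s,\beta(r)}$, because composing with a diffeomorphism of $\R^q$ does not change fibers.

The price is paid along $\del B$. On $A\times[-\varepsilon,0]$ we have $F=\phi_{KT}\circ f_{s,0}$. Where $f_{s,0}\notin\supp Z$ this is just $f_{s,0}$. In the coordinates (c), the fibers of $f_{s,0}$ are tangent to $T_\Sigma\oplus\Span(\del_x,\del_u)$, while those of $F$ are tangent to
\[ T_\Sigma\oplus\Span(\del_x,\ \del_u+c),\qquad c=-K(s)\,T_r'(u)\,Z. \]
After rescaling $u$, this $c$ is a shear with parameters $(s,r)\in O\times(0,1]$. Fill it by Proposition~\ref{prop-fill}, and multiply the leaves by $\Sigma$. The result matches the fibers of $f_{s,0}$ near $x=0$, near $u=-\varepsilon$ and $u=0$, and outside a compact subset of $Y$. It matches the fibers of $F$ near $x=1$.

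Now define $\G_{s,r}$ as follows. On $A\times[-\varepsilon,0]$ use this filling, extended by the fibers of $f_{s,0}$. On $(B\setminus A)\times[-\varepsilon,0]$ use the fibers of $F_{s,r}$. On $\{u\geq0\}$ use $g_{s,\beta(r)}^*\M_s$, and everywhere else use $g_{s,0}^*\M_s$. For $(s,r)$ outside a compact subset of $O\times(0,1]$ all these pieces equal $g_{s,0}^*\M_s$, so the family extends over $S\times I$. It has the required properties, with $\kappa=\beta$.
\end{proof}

\begin{proof}[Proof of the Deformation Theorem~\ref{thm-deform}]
Start from the holonomic splice of Section~\ref{sec-collar}.

\smallskip
{\bf A.} \emph{Making all points good.}
Let $\hat g_{s,t}$ be the perturbation given by Lemma~\ref{lemma-general}. Choose $\varrho(s)\in[0,1]$ equal to $0$ near $\del S$, and equal to $1$ wherever $g_{s,t}$ depends on $t$. The path $\hat g_{s,\varrho(s)t}$ is $C^1$--close to $g_{s,\varrho(s)t}=g_{s,t}$, and agrees with it near the ends of the collar. It is independent of $t$ near $\del S$. Replace $g_{s,t}$ by this path, and change $g^\pm_s$ on the collar accordingly. Geodesic interpolation joins the old splice to the new one.

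\smallskip
{\bf B.} \emph{Breaking the path into steps.}
Apply Lemma~\ref{lemma-step} at each point of the compact set $V\times S\times I$, and take a Lebesgue number. We obtain $d>0$ with the following property. A family of paths is absorbable if it depends on $t$ only over a subset of $V\times S$ of diameter less than $d$, and stays $C^1$--closer than $d$ to $g_{s,t_0}$ for some fixed $t_0$.

Choose a partition of unity $\varphi_1,\dots,\varphi_m$ on $V\times S$ with supports of diameter less than $d$, and then a large integer $L$. As $t$ goes from $0$ to $1$, let $\Theta_t(v,s)$ pass in lexicographic order through the functions
\[ \tfrac1L\,(j+\varphi_1+\dots+\varphi_i),\qquad 0\leq j<L,\quad 0\leq i\leq m, \]
moving from each to the next by convex interpolation, stationary at both ends. Put
\[ g'_{s,t}(v,u)=g_{s,\Theta_t(v,s)}(v,u). \]
Since $d_V\Theta_t=O(1/L)$, these maps are transverse for large $L$. The same is true when $\Theta_t$ is replaced by a convex combination of $\Theta_t$ and $t$. So we may replace the path $g$ by $g'$, which has the same ends and is still independent of $t$ near $\del S$. Each step of $g'$ moves only over the support of one $\varphi_i$, and stays within $O(1/L)$ of some $g_{s,j/L}$ in the $C^1$ norm. Hence each step is absorbable, and so is $g'$.

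\smallskip
{\bf C.} \emph{Absorbing the path.}
Let $\G_{s,r}$ and $\kappa$ absorb $g'$. Define formal foliations $\M_{s,r}$ on $M$ as follows. Outside the collar use $(g_s^\pm)^*\M_s$. On $V\times[-1,0]$ use $\G_{s,r}$. On $V\times[0,1]$ use the pull-back of $\M_s$ through
\[ (x,x')\longmapsto g'_{s,\ \kappa(r)+(1-\kappa(r))\beta(u(x))}(x'). \]
These pieces agree near their common boundaries. For $r=0$ we get the formal foliation of our splice, which is homotopic to the original family. For $s$ near $\del S$ the path $g'$ is constant, so $\M_{s,r}$ is genuine. For $r=1$ the last formula reduces to $g'_{s,1}(x')$, so $\M_{s,1}$ is genuine for every $s$.
\end{proof}

\section{Appendix}
\label{sec-appendix}

\begin{proof}[Proof of Lemma~\ref{lemma-general}]
Write $\Lambda=S\times I$ and $\lambda=(s,t)$. Being good at all points of a compact subset of $V\times\Lambda$ is a $C^1$--open condition on the family. By compactness, it is therefore enough to prove the following local statement:

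\smallskip
\emph{Each $(v_0,\lambda_0)$ has a compact neighborhood on which every family $C^1$--close to $g$ can be made good, by an arbitrarily small perturbation supported near $V\times0$.}
\smallskip

Choose foliation charts around $g_{\lambda_0}(v_0,0)$, write $f_\lambda=\pi_s\circ g_\lambda$, and put $e=\del_uf_{\lambda_0}(v_0,0)$. If $\ell\neq0$ kills $d_Vf_{\lambda_0}$ at $(v_0,0)$, then $\ell(e)\neq0$, because $f_{\lambda_0}$ is a submersion. So the inequality in (G1) holds at that point. It then holds on a closed ball $B_0$ around $v_0$, for all $\lambda$ near a compact neighborhood $\Lambda_0$ of $\lambda_0$, and for all families close to $g$. It also holds on every smaller ball.

Fix an integer $m>q+\dim\Lambda$. Choose closed balls $B_1,\dots,B_m\subset\Int B_0$, centered at $v_0$ and with different radii, and a still smaller closed ball $B'$ around $v_0$. We will achieve (G2) on $B'\times\Lambda_0$. All perturbations change only the $\R^q$--coordinate in the foliation charts, and are cut off outside a neighborhood of $B_0\times0\times\Lambda_0$.

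After a first perturbation, $h_\lambda=f_\lambda(\cdot,0)$ depends smoothly on $\lambda$ near $B_0\times\Lambda_0$. Consider the smooth map
\begin{gather*}
\Psi\colon\ \del B_1\times\dots\times\del B_m\times\Lambda_0\times\R^q\longrightarrow(\R^q)^m,\\
\Psi(b_1,\dots,b_m,\lambda,y)=\bigl(h_\lambda(b_1)-y,\ \dots,\ h_\lambda(b_m)-y\bigr).
\end{gather*}
Suppose that, for each $j$, the restriction of $h_\lambda$ to $\del B_j$ has rank less than $q$ at $b_j$. Then the rank of $\Psi$ is at most
\[ m(q-1)+\dim\Lambda+q<mq, \]
so we are at a critical point of $\Psi$. By Sard's theorem, $\Psi$ has arbitrarily small regular values $(c_1,\dots,c_m)$. For such a value, subtract $c_j$ from $f_\lambda$ near $\del B_j\times0$, for all $\lambda\in\Lambda_0$, using cut-offs with disjoint supports.

After this, no $y\in\R^q$ is a critical value on all $m$ spheres $\del B_j$ for the same $\lambda\in\Lambda_0$. Otherwise $(c_1,\dots,c_m)$ would be a critical value of $\Psi$. In particular, for each $(v,\lambda)\in B'\times\Lambda_0$, the value $f_\lambda(v,0)$ is regular on some $\del B_j$. The ball $B_j$ and the vector $e$ then satisfy (G1) and (G2).
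\end{proof}

\end{document}
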